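\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[Sharp Szpiro and Arakelov inequalities]{The sharp Szpiro and Arakelov
inequalities \\ for curves in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field, of characteristic $p>0$
unless we say otherwise. Consider a semistable fibration $f:X\to B$ from a
smooth projective surface to a smooth projective curve over $k$. By this we
mean that the fibers are connected, reduced and nodal, that they contain no
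$(-1)$-curve, and that the generic fiber $C$ is a smooth curve of genus
$g\geq 2$ over $K=k(B)$. Write $b$ for the genus of $B$, $S\subset B$ for the
set of points with singular fiber, and $\omega$ for $\omega_{X/B}$. We put
\[ \beta=2b-2+\#S,\qquad \lambda=\deg f_*\omega, \]
and denote by $\delta$ the total number of nodes in the fibers. The
\emph{Kodaira--Spencer class} of $f$ is the class of the extension
\begin{equation}\label{eq:ks}
0\to \OO_C\otimes_K\Omega_{K/k}\to\Omega_{C/k}\to\Omega_{C/K}\to 0 .
\end{equation}

In characteristic $0$, a non-isotrivial $f$ satisfies
\begin{equation}\label{eq:char0}
\omega^2\leq(2g-2)\beta,\qquad \lambda\leq\frac g2\,\beta,\qquad
\delta\leq(4g+2)\beta,\qquad \mu(\mathcal E)\leq\frac\nu2\,\beta ,
\end{equation}
where $\mathcal E$ is any nonzero subsheaf of $f_*\omega^{\otimes\nu}$,
$\nu\geq1$, and $\mu$ is the slope. These are the canonical class inequality
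\cite{Vo}, the Arakelov inequality \cite{Ar,Fa}, the Szpiro inequality in
higher genus \cite{Be}, and the inequality of Viehweg and Zuo (see
\cite[Theorem 1.1]{LSZ}). In characteristic $p$, a Frobenius base change
multiplies the left-hand sides by $p$ and does not change $\beta$. One
therefore assumes that the Kodaira--Spencer class is nonzero, and the following
question arises.

\begin{prob}\label{prob}
For fibrations in characteristic $p$ with nonzero Kodaira--Spencer class, what
are the best constants in the inequalities \eqref{eq:char0}? In particular, can
they be taken linear in $g$?
\end{prob}

The known results are as follows.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item (Szpiro \cite{Sz1}, \cite[Th\'eor\`eme 3]{Sz2}). If the Kodaira--Spencer
class is nonzero, then $0<\omega^2<4g(g-1)\beta$.
\item (Lu--Sheng--Zuo \cite{LSZ}, Yuan--Zhang \cite{YZ}). Under the same
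hypothesis, $\mu(\mathcal E)<2\nu g\beta$, and so $\lambda<2g^2\beta$. The
second paper improves the coefficient $2g^2$ to $g^2$.
\item (Sun--Xu \cite{SX}). If $X$ is Hodge--Witt and $\#S\geq2$, then
$\lambda\leq g\beta/2$ and $\omega^2\leq 6g\beta$. The same bound for $\lambda$
had been obtained by Xu under a lifting hypothesis; see the introduction of
\cite{SX}.
\end{enumerate}
Thus the general bounds for $\omega^2$ and $\lambda$ are quadratic in $g$, and
the linear ones need an additional hypothesis. We know of no earlier example
showing that quadratic growth occurs.

We solve Problem \ref{prob} for every genus and every odd $p$. For $p=2$ we
show that the answer is different and still quadratic in $g$, but we do not
find the exact constants.

\begin{thm}\label{main}
Let $g\geq2$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item
Every semistable fibration of genus $g$ with nonzero Kodaira--Spencer class
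satisfies
\[ \omega^2\leq 2g(g-1)\beta,\qquad \lambda\leq\frac{g^2}{2}\,\beta,\qquad
\delta\leq 2g(2g+1)\beta, \]
and, for every $\nu\geq1$ and every nonzero subsheaf
$\mathcal E\subset f_*\omega^{\otimes\nu}$,
\[ \mu(\mathcal E)\leq\frac{\nu(2g-1)}{2}\,\beta . \]
\item
If $p$ is odd, then none of these constants can be lowered. There is a sequence
of hyperelliptic fibrations of genus $g$ over $k$, with nonzero
Kodaira--Spencer class, which approaches all of them simultaneously.
\item
If $p=2$ and $g\geq3$, then
\[ \frac{g(7g-9)}{6}\leq\sup\frac{\omega^2}{\beta}\leq\frac{4g(g-1)}{3}, \]
where the supremum is over all fibrations as in \emph{(1)}.
\end{enumerate}
\end{thm}

In odd characteristic, the optimal constants for $\omega^2$, $\lambda$ and
$\delta$ are therefore exactly $g$ times those of \eqref{eq:char0}, and they do
not depend on $p$.

The upper bounds come from the instability of the Frobenius pull-backs of the
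logarithmic cotangent bundle of $X$. The examples come from the Hermitian curve
of degree $q+1$, where $q$ is a power of $p$. We take double covers of its
tangent lines, branched at the point of contact and at the intersections with
$2g+1$ fixed lines. Two of the latter points always collide to order $q$, so
there are few singular fibers. Frobenius pull-back is a familiar way to produce
such tangencies (see \cite{Sz1,Ur}), but it kills the Kodaira--Spencer class.
Here the class survives because the point of contact moves separably.

\section{Some remarks on the logarithmic cotangent bundle}

Let $f:X\to B$ be any semistable fibration of genus $g$. We denote by $F$ the
class of a fiber and by $\equiv$ numerical equivalence, and we put
\[ d=2g-2,\qquad \eta=\frac{\omega^2}{4g(g-1)}=\frac{\omega^2}{d(d+2)} . \]
We use the Hodge index theorem in the following form: a $\mathbb Q$-divisor $Z$
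with $Z\cdot F=0$ satisfies $Z^2\leq0$.

The first lemma goes back to Arakelov and Szpiro \cite{Ar,Sz2}. We include its
short proof.

\begin{lem}\label{nef}
The class $\omega-\eta F$ is nef, and $\eta\geq0$.
\end{lem}

\begin{proof}
The class has nonnegative degree on vertical curves, since $f$ is relatively
minimal. Let $\Gamma$ be a horizontal irreducible curve and $B'$ its
normalization. The surface $X\times_BB'$ has only singularities of type $A$,
whether or not $B'\to B$ is separable. Its minimal resolution is a semistable
fibration over $B'$, whose relative dualizing sheaf $\omega'$ is the pull-back
of $\omega$. It has a section $P$ with $\omega'\cdot P=-P^2=\omega\cdot\Gamma$.
As $dP-\omega'$ has degree $0$ on the fibers,
\[ 0\geq(dP-\omega')^2=-d(d+2)\,\omega\cdot\Gamma+(F\cdot\Gamma)\,\omega^2 . \]
This says that $(\omega-\eta F)\cdot\Gamma\geq0$. Finally,
$d^2\eta=(\omega-\eta F)^2\geq0$.
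\end{proof}

Let $E=\Omega_X(\log f^{-1}(S))$. We write $\Fr$ for the absolute Frobenius of
$X$ and put $E_n=(\Fr^n)^*E$. There are exact sequences of vector bundles
\begin{equation}\label{eq:En}
0\to f^*\Omega_B(S)^{\otimes p^n}\to E_n\to\omega^{\otimes p^n}\to0 ,
\end{equation}
and for $n=0$ the restriction to $C$ is \eqref{eq:ks}. In particular
\begin{equation}\label{eq:chern}
c_1(E_n)\equiv p^n(\omega+\beta F),\qquad c_2(E_n)=p^{2n}d\beta .
\end{equation}
A saturated subsheaf $L\subset E_n$ of rank one is reflexive, hence invertible.
Its quotient is $I_Z\otimes L'$, where $L'=\det E_n\otimes L^{-1}$ and $Z$ is a
finite subscheme.

\begin{Def}
For a saturated invertible subsheaf $L\subset E_n$, we put
\[ m(L)=d-p^{-n}\,L\cdot F . \]
We call $L$ \emph{destabilizing} if $m(L)<g-1$, that is, if
$L\cdot F>L'\cdot F$.
\end{Def}

The next proposition is our basic estimate. Its proof compares $c_2$ with the
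Hodge index theorem, as in the method of Bogomolov and Reider, and then applies
Lemma \ref{nef}.

\begin{prop}\label{estimate}
Let $L\subset E_n$ be a saturated invertible subsheaf with $0<m(L)\leq g-1$.
Then
\[ \bigl(m(L)+1\bigr)\,\eta\leq\beta . \]
\end{prop}

\begin{proof}
Put $m=m(L)$. Since $L\cdot F>0$, the sheaf $L$ has no nonzero map to the first
term of \eqref{eq:En}. So $L\to\omega^{\otimes p^n}$ is nonzero, and there is
an effective $\mathbb Q$-divisor $M$ with
\[ L\equiv p^n(\omega-M),\qquad L'\equiv p^n(M+\beta F),\qquad M\cdot F=m . \]
Put $x=\omega\cdot M$. We have $c_2(E_n)=L\cdot L'+\mathrm{length}(Z)$, so
\eqref{eq:chern} gives $d\beta\geq x-M^2+(d-m)\beta$, that is,
\[ M^2\geq x-m\beta . \]
The divisor $dM-m\omega$ has degree $0$ on the fibers, so
\[ d^2M^2\leq 2dmx-m^2\omega^2 . \]
Eliminating $M^2$, we get
\[ d(d-2m)\,x+m^2\omega^2\leq d^2m\beta . \]
Here $d-2m\geq0$, and $x\geq m\eta$ by Lemma \ref{nef}. The left-hand side is
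therefore at least
\[ dm\eta\,\bigl(d-2m+m(d+2)\bigr)=d^2m\,(m+1)\,\eta . \]
It remains to divide by $d^2m$.
\end{proof}

To apply the proposition we need lower bounds for $m(L)$. For $n\geq1$ they
come from a standard use of the canonical connection (compare \cite{SB,La}).

\begin{lem}\label{descent}
Let $n\geq1$. Suppose that $L\subset E_n$ is destabilizing and that $E_{n-1}$
has no destabilizing subsheaf. Then there is a nonzero map
$L\otimes L'^{-1}\to E$.
\end{lem}

\begin{proof}
Let $\nabla$ be the canonical connection on $E_n=\Fr^*E_{n-1}$. The composite
\[ L\xrightarrow{\ \nabla\ }E_n\otimes\Omega_X\to(E_n/L)\otimes\Omega_X
\subset L'\otimes\Omega_X \]
is $\OO_X$-linear. If it were zero, $L$ would be stable under $\nabla$. By
Cartier descent \cite[Theorem 5.1]{Ka}, we would then have $L=\Fr^*L_0$ for a
subsheaf $L_0\subset E_{n-1}$. As $\Fr$ is faithfully flat, $L_0$ would be
invertible and saturated, and $m(L_0)=m(L)$, contrary to the hypothesis. So we
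have a nonzero map $L\otimes L'^{-1}\to\Omega_X\subset E$.
\end{proof}

For $n=0$ they come from the Kodaira--Spencer class.

\begin{lem}\label{pole}
Suppose that the Kodaira--Spencer class is nonzero, and let $L\subset E$ be
destabilizing. Then $m(L)\geq1$. If $p=2$ and $g\geq3$, then $m(L)\geq2$.
\end{lem}

\begin{proof}
As above, $L|_C$ maps isomorphically onto $\Omega_{C/K}(-M_C)$ for an effective
divisor $M_C$ of degree $m(L)$ on $C$. If $M_C=0$, then \eqref{eq:ks} splits.
Hence $m(L)\geq1$.

Now let $p=2$ and $m(L)=1$, so that $M_C$ is a $K$-rational point $P$. Choose
$t\in K$ with $dt\neq0$. Let $D$ be the derivation of $k(X)/k$ which
annihilates $L$ and satisfies $Dt=1$. It is regular on $C\setminus\{P\}$,
because $L$ is a complement to $\OO_C\,dt$ there.

Let $z$ be a uniformizer of $\OO_{C,P}$. Then $dt,dz$ is a basis of
$\Omega_{C/k}$ at $P$; let $\partial_t,\partial_z$ be the dual basis. At $P$
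the sheaf $L$ is generated by $z\,dz+c\,dt$ for some $c\in\OO_{C,P}$, and $c$
is a unit since $L$ is saturated. Thus $D=\partial_t+(c/z)\partial_z$, and
\[ D^2z=\frac{\partial_tc}{z}+\frac{c\,\partial_zc}{z^2}+\frac{c^2}{z^3} . \]
Since $p=2$, the operator $D^2$ is a derivation. It kills $t$, hence all of
$K$. So $D^2$ is a nonzero section of $T_{C/K}(3P)$. This line bundle has
degree $5-2g$, and therefore $g=2$.
\end{proof}

\section{Calculations for families over the Hermitian curve}

\subsection{Definitions and notation}

Fix $g\geq2$, and put
\[ (r,N)=\begin{cases}(2,\,2g+2)&\text{if $p$ is odd,}\\
(3,\,g+2)&\text{if $p=2$.}\end{cases} \]
In both cases $r\neq p$, $N\geq4$ and $2g-2=-2r+N(r-1)$. Let $q>1$ be a power
of $p$, and let $H\subset\PP^2$ be the Hermitian curve
\[ x_0^{q+1}+x_1^{q+1}+x_2^{q+1}=0 . \]
It is smooth, and its canonical degree is $(q+1)(q-2)$. Write
$\mathbf x=(x_0,x_1,x_2)$. To vectors $c_i=(c_{i0},c_{i1},c_{i2})\in k^3$,
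$1\leq i\leq N-1$, we attach the linear forms
\[ \ell_i=c_{i0}^qx_0+c_{i1}^qx_1+c_{i2}^qx_2,\qquad
\ell_{ij}=\det(c_i,c_j,\mathbf x) . \]

\begin{lem}\label{general}
For general $c_1,\dots,c_{N-1}$, the $\binom N2$ forms $\ell_i$ and $\ell_{ij}$
$(i<j)$ cut out reduced and pairwise disjoint divisors on $H$.
\end{lem}

\begin{proof}
These are finitely many open conditions on an irreducible variety, so it is
enough to satisfy them one at a time. Each form can define any line, and a
general line is transverse to $H$. For two different forms in the list, there
is a vector $c_l$ on which exactly one of them depends. Fix the other vectors
generally; in particular they define points outside $H$. As $c_l$ varies, one
line stays fixed. The other runs through all lines, or through all lines
containing a point outside $H$. So it can be made to avoid the finitely many
points of $H$ on the fixed line.
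\end{proof}

We fix such vectors and denote by $\Sigma_0\subset H$ the union of these
divisors, so that $\#\Sigma_0=\binom N2(q+1)$. Consider the rational sections
\[ \theta_{ij}=\frac{\ell_{ij}^{\,q}}{\ell_i\ell_j} \]
of $\OO_H(q-2)$. They satisfy $\theta_{ii}=0$ and $\theta_{ji}=-\theta_{ij}$.
The construction rests on the following identity.

\begin{lem}\label{cocycle}
We have $\theta_{ij}+\theta_{jl}+\theta_{li}=0$ on $H$.
\end{lem}

\begin{proof}
Cramer's rule gives
\[ \ell_{jl}\,c_i+\ell_{li}\,c_j+\ell_{ij}\,c_l=\det(c_i,c_j,c_l)\,\mathbf x .\]
Raise each coordinate to the $q$-th power and take the scalar product with
$\mathbf x$. The result is
\[ \ell_{jl}^{\,q}\ell_i+\ell_{li}^{\,q}\ell_j+\ell_{ij}^{\,q}\ell_l
=\det(c_i,c_j,c_l)^q\,\bigl(x_0^{q+1}+x_1^{q+1}+x_2^{q+1}\bigr), \]
which vanishes on $H$. Now divide by $\ell_i\ell_j\ell_l$.
\end{proof}

Put $e_i=\theta_{i1}/\theta_{21}\in k(H)$ for $i\leq N-1$, and $e_N=\infty$.
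By Lemma \ref{cocycle},
\begin{equation}\label{eq:diff}
e_1=0,\qquad e_2=1,\qquad e_i-e_j=\theta_{ij}/\theta_{21}\quad(i,j\leq N-1).
\end{equation}

Choose a set $\Sigma\supset\Sigma_0$ of the least possible cardinality
divisible by $r$. If $r=2$ then $\Sigma=\Sigma_0$, since $q+1$ is even. The
line bundle $\OO_H(\Sigma)$ has an $r$-th root. Hence there is a cyclic cover
$B\to H$ of degree $r$ which is totally ramified over $\Sigma$ and \'etale
elsewhere. Choose also $a_1,\dots,a_N\in\{1,\dots,r-1\}$ with sum divisible by
$r$. This is possible for $r=2$ because $N$ is even, and for $r=3$ by taking at
most two of the $a_i$ equal to $2$.

\begin{Def}
We denote by $f_q:X\to B$ the minimal regular model of the curve $C$ over
$K=k(B)$ given by
\[ y^r=\varphi,\qquad\text{where }\ \varphi=\prod_{i=1}^{N-1}(x-e_i)^{a_i} . \]
\end{Def}

All the lower bounds in Theorem \ref{main} will be read off from the next
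result.

\begin{thm}\label{examples}
The morphism $f_q$ is a semistable fibration of genus $g$ with nonzero
Kodaira--Spencer class.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $p$ is odd, then
\begin{align*}
\beta&=2(q+1)(q+2g^2+3g-1), & \omega^2&=4(g-1)(q+1)(gq+1),\\
\lambda&=g(q+1)(gq+1), & \delta&=4(2g+1)(q+1)(gq+1).
\end{align*}
Moreover, $(f_q)_*\omega$ has an invertible subsheaf $\mathcal L$ with
\[ \deg\mathcal L\geq\lambda-(g-1)^2(q+1)(q+2g-1) . \]
\item If $p=2$, then
\[ \beta\leq3(q+1)\Bigl(q-2+\binom{g+2}{2}\Bigr)+6,\qquad
\omega^2=\frac{(7g-9)(q+1)(gq+2)}{2} . \]
\end{enumerate}
\end{thm}

\subsection{Preliminaries to the proof of Theorem \ref{examples}}

We compute on the quotient of $X$ by the covering group, following the
treatment of hyperelliptic families by Cornalba and Harris \cite[\S4]{CH}. In a
family of nodal curves, a node has \emph{thickness} $\tau$ if its local
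equation is $uv=t^\tau$, where $t$ is a uniformizer of the base.

Let $Y_0\to H$ be the stable $N$-pointed curve of genus $0$ with generic fiber
$(\PP^1;e_1,\dots,e_N)$.

\begin{lem}\label{fibers}
Over $H\setminus\Sigma_0$, the family $Y_0$ is the trivial $\PP^1$-bundle with
coordinate $x$. Over a point of $\Sigma_0$, the fiber has two components and
one node. More precisely:
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item over a zero of $\ell_{ij}$, the node separates $e_i,e_j$ from the other
marked points and has thickness $q$;
\item over a zero of $\ell_i$, the node separates $e_i,e_N$ from the other
marked points and has thickness $1$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:diff}, the functions $e_1,\dots,e_{N-1}$ are regular outside
$\Sigma_0$, and their differences are units there. This proves the first
assertion.

Near a point of $\Sigma_0$, trivialize $\OO_H(q-2)$ and choose a uniformizer
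$t_0$. We use the coordinate $x'=\theta_{21}(x-e_j)$, where in case (2) $j$ is
any index different from $i$ and $N$. In this coordinate the finite marked
points are the $\theta_{lj}$, and their differences are the $\theta_{ll'}$.

In case (1), Lemma \ref{general} shows that $\theta_{ij}$ vanishes to order $q$
and that the differences for all other pairs are units. So only $e_i$ and $e_j$
collide. They are separated on a component with coordinate $x'/t_0^q$, and the
node is $x'\cdot(t_0^q/x')=t_0^q$.

In case (2), the $\theta_{lj}$ with $l\neq i$ are regular and have distinct
values, while $\theta_{ij}$ has a simple pole. So only $e_i$ and $e_N$ collide,
and they do so to order $1$.
\end{proof}

Put $Y=Y_0\times_HB$. It is a normal Gorenstein surface, with disjoint sections
$\sigma_1,\dots,\sigma_N$ contained in the smooth locus of $Y\to B$. The base
change multiplies each thickness by $r$. So the sum of the thicknesses of all
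nodes of $Y\to B$ is
\begin{equation}\label{eq:T}
T=r(q+1)\Bigl(\binom{N-1}{2}q+N-1\Bigr)
=\frac r2\,(q+1)(N-1)\bigl((N-2)q+2\bigr).
\end{equation}
We put $\psi_i=\omega_{Y/B}\cdot\sigma_i=-\sigma_i^2$.

\begin{lem}\label{genus0}
We have
\[ \omega_{Y/B}^2=-T,\qquad \sum_{i=1}^N\psi_i=\frac{2(N-2)}{N-1}\,T,\qquad
\psi_N=r(q+1)(q+N-3). \]
\end{lem}

\begin{proof}
The minimal resolution of $Y$ is crepant, so we may compute on it. A fiber with
a node of thickness $\tau$ becomes a chain of $\tau+1$ rational curves, and the
sections meet only the two ends of the chain. Fix $i$, and in each chain
contract successively all the components which do not meet $\sigma_i$. After
$T$ contractions we reach a $\PP^1$-bundle, whence $\omega_{Y/B}^2=-T$.

For $j\neq i$, the images of $\sigma_i$ and $\sigma_j$ in this bundle are
disjoint, so their self-intersections add up to $0$. The contractions do not
change $\sigma_i^2$. They increase $\sigma_j^2$ by $\tau$ for each node of
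thickness $\tau$ which separates $\sigma_i$ from $\sigma_j$. Hence
$\psi_i+\psi_j$ is the total thickness of the nodes separating $\sigma_i$ from
$\sigma_j$. Each node separates $2(N-2)$ pairs of sections, and summing over
all pairs gives the second formula.

Finally, $2\psi_N=(\psi_N+\psi_1)+(\psi_N+\psi_2)-(\psi_1+\psi_2)$. So $\psi_N$
is the total thickness of the nodes separating $\sigma_N$ from both $\sigma_1$
and $\sigma_2$. These nodes lie over the zeros of $\ell_{12}$ and of
$\ell_3,\dots,\ell_{N-1}$, which gives the third formula.
\end{proof}

Let $\pi:X'\to Y$ be the normalization of $Y$ in $k(Y)(\varphi^{1/r})$. We
check directly that it is a family of admissible covers in the sense of
\cite{HM}.

\begin{lem}\label{cover}
The fibers of $X'\to B$ are reduced and nodal, and they are singular exactly
over $\Sigma_0$. We have
\begin{equation}\label{eq:hurwitz}
\omega_{X'/B}\equiv\pi^*\Bigl(\omega_{Y/B}
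+\bigl(1-\tfrac1r\bigr)\sum_{i=1}^N\sigma_i\Bigr).
\end{equation}
The surface $X$ is the minimal resolution of $X'$, and $f_q$ is a semistable
fibration of genus $g$.
\end{lem}

\begin{proof}
The divisor of $\varphi$ on $Y_0$ is supported on the marked sections and on
the fibers over $\Sigma_0$. Its multiplicity along the $i$-th section is
congruent to $a_i$ modulo $r$. We work in complete local rings, where every
unit is an $r$-th power. Over a point of $\Sigma$, we choose uniformizers $t_0$
of $H$ and $t$ of $B$ with $t_0=t^r$.

At a smooth point of a fiber of $Y_0$, we have
$\varphi=(\text{unit})\,t_0^cz^a$. Here $c=0$ unless the point lies over
$\Sigma_0$. If a marked section passes through the point, then $z=0$ is its
equation and $r\nmid a$; otherwise $a=0$. On $Y$ the factor $t_0^c$ is an
$r$-th power. So $\pi$ is locally either \'etale or given by $w^r=z$, and $X'$
is smooth over $B$ there.

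At a node $uv=t_0^\tau$ of $Y_0$, the divisor of $\varphi$ is supported on the
two branches of the fiber. The local class group is cyclic of order $\tau$ and
is generated by either branch. It follows that
$\varphi=(\text{unit})\,t_0^cu^a$ for some integers $a,c$. On $Y$ the node is
$uv=t^{r\tau}$, and the cover is the normalization of $w^r=u^a$. If $r\mid a$,
it is \'etale. Otherwise, since $r$ is prime, it is given by
\[ u=u_1^r,\qquad v=v_1^r,\qquad u_1v_1=t^\tau . \]
In both cases the points above the node are nodes of the fiber of $X'$.

This proves the first assertion. It also shows that, in codimension one, $\pi$
ramifies only along the $\sigma_i$, where it is tame and totally ramified. The
Hurwitz formula gives \eqref{eq:hurwitz} and shows that the generic fiber has
genus $g$.

The minimal resolution of $X'$ is crepant and has reduced nodal fibers. Each
component of a singular fiber of $Y$ meets $j\geq2$ sections, and the divisor
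in parentheses in \eqref{eq:hurwitz} has degree $-1+j(1-1/r)\geq0$ on it. So
the resolution has no vertical $(-1)$-curve, and it is the minimal regular
model $X$.
\end{proof}

\begin{lem}\label{ksnonzero}
The Kodaira--Spencer class of $f_q$ is nonzero.
\end{lem}

\begin{proof}
Let $\partial$ be a nonzero derivation of $K/k$. The function
$e_3=(\ell_{31}/\ell_{21})^q\,\ell_2/\ell_3$ has a simple zero on $H$, and
$B\to H$ is separable. Hence $\partial e_3\neq0$.

Suppose that \eqref{eq:ks} splits. Then $\partial$ extends to a derivation $D$
of $\OO_C$. The extension is unique because $H^0(C,T_{C/K})=0$, so it commutes
with the automorphisms $y\mapsto\zeta y$, $\zeta^r=1$. Thus $Dx\in K(x)$. As
$Dx$ is regular wherever $x$ is, we have $Dx=Q(x)$ for a polynomial
$Q\in K[x]$.

For $i\leq N-1$, the function $x-e_i$ vanishes to order $r\geq2$ at the point
of $C$ above $e_i$. So $D(x-e_i)$ vanishes at that point, which means that
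$Q(e_i)=\partial e_i$. In the same way $D(1/x)=-Q(x)/x^2$ vanishes above
$\infty$, so $\deg Q\leq1$. Since $e_1=0$ and $e_2=1$, we get $Q(0)=Q(1)=0$,
and so $Q=0$. Then $\partial e_3=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{examples}}

After Lemmas \ref{cover} and \ref{ksnonzero}, only the numerical assertions
remain.

\textit{Step 1.} By the Hurwitz formula for $B\to H$,
\[ \beta=2b-2+\#\Sigma_0\leq 2b-2+\#\Sigma
=r\bigl((q+1)(q-2)+\#\Sigma\bigr). \]
For $r=2$ this is an equality, and $\#\Sigma=(g+1)(2g+1)(q+1)$. For $r=3$ we
have $\#\Sigma\leq\binom{g+2}{2}(q+1)+2$. This gives the assertions on $\beta$.

\textit{Step 2.} By \eqref{eq:hurwitz}, Lemma \ref{genus0} and \eqref{eq:T},
\begin{align*}
\omega^2&=r\Bigl(-T+\bigl(1-\tfrac1{r^2}\bigr)\sum_i\psi_i\Bigr)\\
&=\frac{(q+1)\bigl((N-2)q+2\bigr)}{2}\,\bigl(2(r^2-1)(N-2)-r^2(N-1)\bigr).
\end{align*}
The last factor is $4(g-1)$ for $r=2$, and $7g-9$ for $r=3$. This gives the
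values of $\omega^2$ and completes the proof of (2).

\textit{Step 3.} From now on $r=2$. In a singular fiber of $Y$, consider the
component with two marked points. A tame double cover of $\PP^1$ has an even
number of branch points, so the cover of this component is not branched at the
node. Hence $\pi$ is \'etale over the node, and above it lie two nodes of the
same thickness. A node of thickness $\tau$ on $X'$ gives $\tau$ nodes on $X$.
Therefore
\[ \delta=2T=4(2g+1)(q+1)(gq+1). \]
The value of $\lambda$ follows from Noether's formula
$12\lambda=\omega^2+\delta$.

\textit{Step 4.} Let $P$ be the section of $f_q$ above $\sigma_N$. By
\eqref{eq:hurwitz} and Lemma \ref{genus0},
\[ h:=\omega\cdot P=-P^2=\psi_N/2=(q+1)(q+2g-1). \]
Put $V_j=(f_q)_*\bigl(\omega(-jP)\bigr)$ for $j\geq0$. The quotient
$V_j/V_{j+1}$ embeds in $\omega(-jP)|_P$, which has degree $(j+1)h$. Since $P$
is a Weierstrass point of the hyperelliptic curve $C$, this quotient is nonzero
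exactly for $j=0,2,\dots,2g-2$. So $\mathcal L=V_{2g-2}$ is invertible, and
\[ \lambda\leq\deg\mathcal L+\bigl(1+3+\dots+(2g-3)\bigr)h
=\deg\mathcal L+(g-1)^2h . \]
This completes the proof of (1). \qed

\section{Proof of the main theorem}

We use two results from the literature.

The first is the slope inequality of Cornalba--Harris and Xiao,
\begin{equation}\label{eq:slope}
\omega^2\geq\frac{4(g-1)}{g}\,\lambda .
\end{equation}
It holds in every characteristic for relatively minimal fibrations with smooth
generic fiber; see \cite{YZ} or \cite[Theorem 1]{SSZ}.

The second is Shepherd-Barron's form of Bogomolov's theorem
\cite[Theorem 1]{SB}; see also \cite[Theorem 3.2]{La}. Let $G$ be a vector
bundle of rank two on a smooth projective surface over $k$, with
$c_1(G)^2>4c_2(G)$. Then for some $n\geq0$ there is an exact sequence
\[ 0\to L\to(\Fr^n)^*G\to I_Z\otimes L'\to0 \]
in which $L,L'$ are invertible, $Z$ is finite, $(L-L')^2>0$, and $L-L'$ has
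positive degree with respect to an ample divisor. On our surface $X$, the Hodge
index theorem then gives $(L-L')\cdot F>0$.

The following lemma reduces all the inequalities to a bound for $\eta$.

\begin{lem}\label{reduction}
For every semistable fibration of genus $g$ and every nonzero subsheaf
$\mathcal E\subset f_*\omega^{\otimes\nu}$, we have
\[ \lambda\leq g^2\eta,\qquad \delta\leq4g(2g+1)\eta,\qquad
\mu(\mathcal E)\leq\nu(2g-1)\eta . \]
\end{lem}

\begin{proof}
The first inequality is \eqref{eq:slope}. The second follows from it, since
$\delta=12\lambda-4g(g-1)\eta$.

For the third we follow the proof of \cite[Theorem 2.1]{LSZ}, with
$\omega-\eta F$ in place of $\omega$. Replacing $\mathcal E$ by the first step
of its Harder--Narasimhan filtration, we may assume that it is semistable. Let
$A$ be an ample divisor and $\varepsilon>0$ a rational number. By Lemma
\ref{nef}, $\omega-\eta F+\varepsilon A$ is ample. Let $\Gamma$ be a general
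member of a very ample multiple of it. Then $\Gamma$ is smooth, irreducible and
transverse to a given smooth fiber, so $\Gamma\to B$ is separable. The
pull-back of $\mathcal E$ to $\Gamma$ is therefore semistable, and it has a
nonzero map to $\omega^{\otimes\nu}|_\Gamma$. Hence
$\mu(\mathcal E)\,F\cdot\Gamma\leq\nu\,\omega\cdot\Gamma$. Letting
$\varepsilon$ tend to $0$, we obtain
\[ d\,\mu(\mathcal E)\leq\nu(\omega^2-d\eta)=\nu\,d(d+1)\,\eta . \qedhere \]
\end{proof}

We now prove Theorem \ref{main}, beginning with the upper bounds. Suppose that
the Kodaira--Spencer class of $f$ is nonzero. By the definition of $\eta$ and
Lemma \ref{reduction}, it is enough to show that
\begin{equation}\label{eq:goal}
2\eta\leq\beta,\qquad\text{and}\qquad
3\eta\leq\beta\ \text{ if $p=2$ and $g\geq3$.}
\end{equation}
Recall that $\eta\geq0$. By \eqref{eq:chern},
\[ c_1(E)^2-4c_2(E)=\omega^2-2d\beta=2d\,(g\eta-\beta). \]
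If this number is not positive, then $g\eta\leq\beta$, and \eqref{eq:goal}
holds. Otherwise, by Shepherd-Barron's theorem, some $E_n$ has a destabilizing
subsheaf $L$. We take $n$ as small as possible.

First suppose that $n=0$. Then \eqref{eq:goal} follows from Lemma \ref{pole}
and Proposition \ref{estimate}.

Next suppose that $n\geq1$. Since $E$ has no destabilizing subsheaf, every
invertible subsheaf of $E$ has degree at most $g-1$ on $F$. By Lemma
\ref{descent}, this applies to $L\otimes L'^{-1}$. Its degree
\[ \gamma=2L\cdot F-p^nd=2p^n\bigl(g-1-m(L)\bigr) \]
is a positive even integer. Thus $2\leq\gamma\leq g-1$. In particular $g\geq3$,
and
\begin{equation}\label{eq:large}
m(L)=g-1-\frac{\gamma}{2p^n}\geq\frac34\,(g-1).
\end{equation}
If $g\geq4$, then $m(L)>2$, and Proposition \ref{estimate} gives
$3\eta\leq\beta$. If $g=3$, then $\gamma=2=g-1$. The saturation $L_1$ of
$L\otimes L'^{-1}$ in $E$ then has $L_1\cdot F=2$, that is, $m(L_1)=2=g-1$.
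Proposition \ref{estimate}, applied to $L_1$, again gives $3\eta\leq\beta$.
This proves \eqref{eq:goal}, and with it (1) and the upper bound in (3).

For the lower bounds, we take the fibrations $f_q$ of Theorem \ref{examples}
and let $q$ tend to infinity through the powers of $p$. If $p$ is odd, then
\[ \frac{\omega^2}{\beta}\to2g(g-1),\qquad
\frac{\lambda}{\beta}\to\frac{g^2}{2},\qquad
\frac{\delta}{\beta}\to2g(2g+1). \]
Moreover, $\mathcal L^{\otimes\nu}$ is a subsheaf of
$(f_q)_*\omega^{\otimes\nu}$, and
\[ \liminf_{q\to\infty}\frac{\mu(\mathcal L^{\otimes\nu})}{\beta}
\geq\nu\,\frac{g^2-(g-1)^2}{2}=\frac{\nu(2g-1)}{2}. \]
This proves (2). If $p=2$, then $\liminf\omega^2/\beta\geq g(7g-9)/6$, which is
the lower bound in (3). \qed

\begin{rem}
By \cite{Sz1,Sz2}, every non-isotrivial semistable fibration is obtained from
one with nonzero Kodaira--Spencer class by a Frobenius base change of some
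degree $p^e$, followed by minimal resolution. This multiplies $\eta$ by $p^e$
and preserves $\beta$. By Lemma \ref{reduction}, the inequalities of Theorem
\ref{main} (1) hold for all non-isotrivial semistable fibrations with
$p^e\beta$ in place of $\beta$. For odd $p$, the pull-backs of the $f_q$ show
that they are optimal for every $e$.
\end{rem}

\begin{rem}
Quadratic growth is possible only when the Kodaira--Spencer map has small rank.
Let $\rho$ be the rank of the coboundary map
$H^0(C,\Omega_{C/K})\to H^1(C,\OO_C)\otimes\Omega_{K/k}$ of \eqref{eq:ks}. In
the case $n=0$ of the proof, the sections of $\Omega_{C/K}(-M_C)$ lift to
$\Omega_{C/k}$, so $m(L)\geq\rho$. In the other cases we have $g\eta\leq\beta$
or \eqref{eq:large}. Hence, if the Kodaira--Spencer class is nonzero,
\[ \omega^2\leq\max\Bigl\{\frac{4g(g-1)}{\rho+1},\ \frac{16(g-1)}{3}\Bigr\}\,
\beta . \]
\end{rem}

\end{document}
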